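# Primitive ideals and first extensions for basic classical Lie superalgebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every basic classical Lie superalgebra, the inclusions between primitive ideals are governed by the $\mathrm{Ext}^1$-quiver of category $\mathcal O$. For integral weights the inclusion order is the Kazhdan–Lusztig order of Coulembier and Musson, as was known for $\mathfrak{gl}(m|n)$. For arbitrary weights one only has to add the non-integral star reflections. The main step is to show that all Jantzen middles are semisimple. We deduce this from the semisimplicity of the layers of the Jantzen filtration of Verma modules, which we prove using nearby cycles on a hyperplane arrangement.

## 1. Introduction

**1.1.** For a reductive Lie algebra, Duflo [Du] showed that each primitive ideal of the enveloping algebra is the annihilator $J(\lambda)$ of a simple highest weight module $L(\lambda)$. The inclusions between these ideals were determined by Vogan [Vo], following a conjecture of Joseph. Given the Kazhdan–Lusztig (KL) conjecture, the answer depends on two data only: the first extensions between the modules $L(\lambda)$, and the simple reflections for which they are locally finite.

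**1.2.** Musson [Mu1] extended Duflo's theorem to classical Lie superalgebras. Coulembier and Mazorchuk [CMa] produced inclusions by means of twisting functors $T_s$. Coulembier and Musson [CMu] used the above two data to define a *KL order* $\unlhd$, and conjectured that it is the inclusion order for $\mathfrak{gl}(m|n)$.

Coulembier [Co] proved that, for basic classical Lie superalgebras, the inclusion order is an a priori larger *completed KL order* $\unlhd^c$, which records all composition factors of the modules $T_sL(\nu)$. The two orders agree if the radicals of these modules, the *Jantzen middles*, are semisimple. He proved this semisimplicity for integral weights, assuming that $\mathcal O$ admits suitable abstract KL theories. By [CLW, BLW] the assumption holds for $\mathfrak{gl}(m|n)$, and the conjecture followed.

Later, Chen, Cheng and Luo [CCL] treated non-integral blocks of $D(2,1;\alpha)$ by explicit computation, and Chen and Coulembier [CC] described the primitive spectrum of the periplectic superalgebra through twisting functors. Chen [Ch] found non-semisimple Jantzen middles in the periplectic case. For basic classical Lie superalgebras their semisimplicity, raised as a question in [Co, 6.3], has to our knowledge remained open.

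**1.3.** We remove the assumption on KL theories and the restriction to integral weights. For *every* basic classical Lie superalgebra we prove the following.

- For all $\lambda,\nu\in\mathfrak h^*$, we have $J(\nu)\subset J(\lambda)$ if and only if $\nu\unlhd\lambda$ (Theorem 6.1).
- All Jantzen middles are semisimple (Theorem 5.1).

Both rest on Theorem 4.1, which states that the Jantzen filtration of any Verma module has semisimple layers. Su and Zhang [SZ] obtained results of this kind for certain parabolic Verma modules. Our proofs are uniform in the type and use no character formulae.

**1.4.** For Lie algebras, Beilinson and Bernstein [BB] identified the Jantzen filtration with a filtration coming from nearby cycles on the flag variety. We use their idea, but replace the flag variety by a configuration space of points on a line. The relation between such spaces and contravariant forms is due to Schechtman and Varchenko [SV], and underlies the theory of factorizable sheaves [BFS]. Proposition 3.6 and Lemma 3.7 are versions of results of Khoroshkin and Varchenko [KV] on quiver $D$-modules; we prove them directly in the form we need. For a related conjectural picture for quantum groups, see [BF].

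The deep input is Kashiwara's conjecture on nearby cycles, now a theorem. Such input is to be expected, since for Lie algebras the semisimplicity of Jantzen middles is equivalent to the KL conjecture [AS]. Our passage from Jantzen layers to Jantzen middles is in the spirit of Gabber and Joseph [GJ], but does not need the compatibility of Jantzen filtrations with embeddings of Verma modules.

**1.5.** Section 2 fixes notation and states the results we quote. Section 3 contains the geometric argument, which is applied to Verma modules in Section 4. Section 5 deals with Jantzen middles and Section 6 with the primitive spectrum.

**1.6.** We do not treat the queer superalgebras, and we do not prove that $\mathcal O$ admits an abstract KL theory. Theorem 6.1 fails for the periplectic superalgebra, see Remark 6.2.

## 2. Preliminaries

**2.1.** We work over $\mathbb C$, and $\mathfrak g$ is one of
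$$\mathfrak{gl}(m|n),\quad \mathfrak{sl}(m|n),\quad \mathfrak{psl}(n|n),\quad \mathfrak{osp}(m|2n),\quad D(2,1;\alpha),\quad G(3),\quad F(4).\tag{2.1}$$
See [Mu2] for background. Fix Cartan and Borel subalgebras $\mathfrak h\subset\mathfrak b$. The category $\mathcal O$ depends only on $\mathfrak b_{\bar0}$, and its objects have finite length. We write $L(\lambda)$ for the simple highest weight modules and $J(\lambda)$ for their annihilators in $U(\mathfrak g)$. Parity shifts are ignored throughout.

**2.2.** A *simple reflection* is a reflection $s=s_\alpha$ with $\alpha$ a simple root of $\mathfrak g_{\bar0}$. Let $e,h,f$ be the corresponding $\mathfrak{sl}(2)$-triple. A module in $\mathcal O$ is *$s$-finite* if $f$ acts locally nilpotently, and *$s$-free* if $f$ acts injectively. Each simple module is one or the other.

Let $M_f$ be the Ore localisation of $M$ at $f$. The module $T_sM$ is the cokernel of $M\to M_f$, twisted by the automorphism $\exp(\mathrm{ad}\,e)\exp(-\mathrm{ad}\,f)\exp(\mathrm{ad}\,e)$. This twist does not change the isomorphism class of a module which is locally finite for $\mathfrak{sl}(2)$.

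By [CMa, Sections 5 and 8], $T_s$ preserves $\mathcal O$ and kills $s$-finite modules. Moreover, if $\nu(h)\notin\mathbb Z$, then $T_sL(\nu)$ is a simple module $L(s*\nu)$. To compute $s*\nu$, one passes by odd reflections to a Borel subalgebra for which $\alpha$ or $\alpha/2$ is simple, applies the $\rho$-shifted reflection, and passes back.

**2.3.** The *KL order* $\unlhd$ is the quasi-order on $\mathfrak h^*$ generated by the following relations.

1. $\nu\unlhd\lambda$ if $\mathrm{Ext}^1_{\mathcal O}(L(\lambda),L(\nu))\neq0$ and, for some simple reflection $s$, the module $L(\lambda)$ is $s$-finite and $L(\nu)$ is $s$-free.
2. $\nu\unlhd s*\nu$ if $s$ is a simple reflection with $\nu(h)\notin\mathbb Z$.

For integral weights only (1) occurs, and this is the order of [CMu, Definition 5.3]. The *completed KL order* $\unlhd^c$ is generated by setting $\nu\unlhd^c\lambda$ whenever $L(\lambda)$ is a subquotient of some $T_sL(\nu)$.

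**Theorem 2.4** ([Co, Theorem 7.2]). *For $\mathfrak g$ in (2.1) and $\lambda,\nu\in\mathfrak h^*$, we have $J(\nu)\subset J(\lambda)$ if and only if $\nu\unlhd^c\lambda$.*

**2.5.** We call $\mathfrak g$ *contragredient* if it is not $\mathfrak{sl}(n|n)$ or $\mathfrak{psl}(n|n)$. In that case the invariant form $(\cdot,\cdot)$ is non-degenerate on $\mathfrak h^*$, and the simple roots $\beta_1,\dots,\beta_r$ of $\mathfrak b$ are linearly independent. Choose generators $x_c\in\mathfrak g_{\beta_c}$ of $\mathfrak n^+$ and $y_c\in\mathfrak g_{-\beta_c}$ of $\mathfrak n^-$ such that $[x_c,y_c]$ acts on weight $\mu$ by $(\mu,\beta_c)$. The algebra $U(\mathfrak g)$ has an anti-involution which fixes $\mathfrak h$ and exchanges $x_c$ and $y_c$. Contravariant forms are taken with respect to it.

Set $A=\mathbb C[[z]]$. We call $\xi\in\mathfrak h^*$ *positive* if $(\xi,\beta_c)\in\mathbb Z_{>0}$ for all $c$. The positive elements span $\mathfrak h^*$. For positive $\xi$, let $\Delta_A=\Delta_A(\lambda)$ be the Verma module over $A$ of highest weight $\lambda+z\xi$, with generator $v_\lambda$ and contravariant form normalised by $\langle v_\lambda,v_\lambda\rangle=1$. The form is non-degenerate over $\mathbb C((z))$: by the Casimir operator, a singular vector of weight $\lambda+z\xi-\gamma$ forces $(\xi,\gamma)=0$, so $\gamma=0$. For $k\in\mathbb Z$, put
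$$\Delta_A^k=\{m\in\Delta_A\mid \langle m,\Delta_A\rangle\subset z^kA\},\qquad Y^k=\Delta_A^k/(\Delta_A^{k+1}+z\Delta_A^{k-1}).$$
The $Y^k$ vanish for $k<0$, and are the layers of the Jantzen filtration of the Verma module $\Delta_A/z\Delta_A$. The form $z^{-k}\langle\cdot,\cdot\rangle$ induces a non-degenerate contravariant form on $Y^k$.

**2.6.** Let $\varphi$ be a regular function on a smooth complex variety $X$, and let $\mathcal I$ be a simple regular holonomic $D$-module on the open set $j:\{\varphi\ne0\}\hookrightarrow X$. We quote two results.

(a) Let $\mathcal E_!$ and $\mathcal E_*$ be the inverse limits over $n$ of the extensions by $j_!$ and $j_*$ of $\mathcal I\varphi^z\otimes A/z^n$. They have no $z$-torsion, and $\mathcal E_!\to\mathcal E_*$ is injective. The cokernel $\Psi$ is the module of unipotent nearby cycles of $\mathcal I$, on which $z$ acts as the logarithm of monodromy, up to a scalar. See [Be] and [BB, Section 4].

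(b) The graded pieces of the monodromy filtration of $\Psi$ are semisimple. This is the nearby cycles part of Kashiwara's conjecture, in the regular case. It was proved by Drinfeld [Dr], together with [BK, Ga], and by Sabbah [Sa] and Mochizuki [Mo].

**Corollary 2.7.** *Let $\mathcal I_n$ be the minimal extension to $X$ of $\mathcal I\varphi^z\otimes A/z^n$. Then the subquotient $\ker z/(\ker z\cap\operatorname{im}z)$ of $\mathcal I_n$ is semisimple.*

*Proof.* For $n=1$ it is the simple module $j_{!*}\mathcal I$. Let $k=n-1\ge1$. As $\mathcal I_n=\mathcal E_!/(\mathcal E_!\cap z^n\mathcal E_*)$, the subquotient is
$$(\mathcal E_!\cap z^k\mathcal E_*)\big/(z\mathcal E_!\cap z^k\mathcal E_*+\mathcal E_!\cap z^{k+1}\mathcal E_*).$$
Division by $z^k$ identifies it with the subquotient $\ker z^k/(\ker z^{k-1}+z\ker z^{k+1})$ of $\Psi$. This is the primitive part of $\mathrm{gr}_{k-1}\Psi$. $\square$

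## 3. Logarithmic forms

**3.1.** Fix $N\geq1$ and set $I=\{1,\dots,N\}$. Let $X=\mathbb C^N$ have coordinates $t_i$, and put $t_0=0$. We consider the hyperplanes $H=\{t_i=t_j\}$ for $0\le i<j\le N$, with equations $\ell_H=t_i-t_j$ and forms $\theta_{ij}=\theta_{ji}=d\ell_H/\ell_H$. The intersections of hyperplanes, called *flats*, correspond to partitions of $I\cup\{0\}$ into blocks.

Let $\mathcal A$ be the algebra of differential forms generated by the $\theta_{ij}$. The following facts are due to Arnold and Brieskorn, see [OT]. We have $\mathcal A=\bigoplus_F\mathcal A_F$, where $F$ runs over the flats and $\mathcal A_F$ is spanned by the products of the $\theta_{ij}$ over the edges of a forest whose components are the blocks of $F$. The space $\mathcal A_F$ injects into the cohomology of the complement of the hyperplanes containing $F$. For $J\subset I$ we use the subscript $J$ for the flat $\{t_j=0,\ j\in J\}$, so $I$ stands for the origin. We have $\dim\mathcal A_J=|J|!$.

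**3.2.** Fix symmetric parameters $a_{ij}\in\mathbb C$ for distinct $i,j\in I$, and $a_{0i}\in\mathbb C+\xi_iz$ with $\xi_i\in\mathbb Z_{>0}$. Set
$$V=\mathcal A\otimes A,\qquad \eta=\sum_{i<j}a_{ij}\theta_{ij},\qquad \eta_{B,C}=\sum_{i\in B,\,j\in C}a_{ij}\theta_{ij}\quad(B\cap C=\emptyset).$$
Let $\delta$ be contraction with the Euler vector field. It is the odd derivation with $\delta\theta_{ij}=1$. We call an $A$-submodule of $V$, or of $V/z^nV$, *stable* if it is graded by the flats and preserved by $\delta$ and $\eta\wedge-$.

For $\omega\in V_F$, the components of $\eta\wedge\omega$ are the forms $\eta_{B,C}\wedge\omega$, one for each merger of two blocks $B,C$ of $F$. Let $V^0$ be the $A$-span of the forms obtained from $1$ by sequences of mergers. It is stable, by induction and the identity
$$\delta(\eta_{B,C}\wedge\omega)=(\delta\eta_{B,C})\,\omega-\eta_{B,C}\wedge\delta\omega,$$
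since $\eta_{B,C}$ is additive in $B$ and $C$. Hence $V^k:=V^0\cap z^kV$ is stable for all $k\in\mathbb Z$.

For $i\in I\setminus J$, let $\mathbf f_i:V_J\to V_{J\cup i}$ be multiplication by $\eta_{\{i\},J\cup 0}$, and let $\mathbf e_i:V_{J\cup i}\to V_J$ be the corresponding component of $\delta$.

**Theorem 3.3.** *Let $k\ge0$. Each $\omega\in V^k_I$ can be written as $\omega=\omega'+\sum_{i\in I}\mathbf f_i\omega_i$, where $\omega_i\in V^k_{I\setminus i}$ and $\delta\omega'\in V^{k+1}+zV^{k-1}$.*

We start with a version of the Jacobi identity.

**Lemma 3.4.** *Let $B,J\subset I$ be disjoint, with $B\ne\emptyset$, and set $Z=J\cup\{0\}$. Let $F$ be the flat whose blocks are $B$, $Z$ and singletons. Then*
$$\eta_{B,Z}\wedge V^k_F\subset\sum_{i\in B}\mathbf f_iV^k_{(J\cup B)\setminus i}.$$
*In particular, each $V^0_J$ is spanned by the elements $\mathbf f_{i_1}\cdots\mathbf f_{i_m}1$.*

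*Proof.* Let $\tau_B$ be the $\mathbb C$-span of the forms obtained from $1$ by merging the elements of $B$ into one block. These do not involve $z$. Mergers inside $B$ and inside $Z$ anticommute and involve disjoint variables. So $V^0_F\cong\tau_B\otimes V_J^0$, and hence $V^k_F=\tau_B\wedge V^k_J$.

We use induction on $|B|$, the case $|B|=1$ being clear. Otherwise $\tau_B$ is spanned by forms $\eta_{B',B''}\wedge\tau'\wedge\tau''$, with $B=B'\sqcup B''$, $\tau'\in\tau_{B'}$ and $\tau''\in\tau_{B''}$. We have
$$\eta_{B,Z}\wedge\eta_{B',B''}=-\eta_{B',B''\cup Z}\wedge\eta_{B'',Z}-\eta_{B'',B'\cup Z}\wedge\eta_{B',Z}.$$
For $\omega\in V_J^k$, the form $\eta_{B'',Z}\wedge\tau''\wedge\omega$ lies in $V^k_{J\cup B''}$. So the induction hypothesis for $B'$ deals with the first term, and the second is symmetric. The last claim follows by considering the final merger in a sequence. $\square$

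**3.5.** Let $D$ be the Weyl algebra of $X$, let $Q=\prod_H\ell_H$ and let $R=\mathbb C[X][Q^{-1}]$. For $\kappa\in\mathbb C$ and $n\ge1$, we make $\mathcal M=R\otimes A/z^n$ into a $D$-module by letting $\partial_v$, for $v\in X$, act as the usual derivative plus multiplication by $\kappa\eta(v)$. This module is regular holonomic. It is graded by the degree of rational functions.

For each flat $F$, let $\varpi_F$ be the wedge product of the differentials of a basis of the linear forms vanishing on $F$. Set $\bar V=V/z^nV$. Each $\omega\in\bar V_F$ equals $[\omega]\varpi_F$ for a unique $[\omega]\in\mathcal M$, of degree $-\operatorname{codim}F$.

If a linear form $\ell$ vanishes on $F$, then $d\ell\wedge\omega=0$, so $\ell\omega=d\ell\wedge\delta\omega$. If $v\in F$, then $\iota_v\omega=0$, so $\eta(v)\omega=\iota_v(\eta\wedge\omega)$; moreover, the function $[\omega]$ is constant in the direction $v$. For such $\ell$ and $v$ we therefore have in $\mathcal M$
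$$\ell\,[\omega]=\sum_{G\supset F}c_G(\ell)\,[(\delta\omega)_G],\qquad \partial_v[\omega]=\kappa\sum_{G\subset F}c_G(v)\,[(\eta\wedge\omega)_G].\tag{3.1}$$
The sums run over flats whose dimension differs from that of $F$ by one. The scalar $c_G(\ell)$ vanishes exactly when $\ell|_G=0$, and $c_G(v)$ vanishes exactly when $v\in G$.

Let $\mathsf L\subset D$ be the span of the $t_i$ and $\partial_i$, and let $D_r$ be the span of products of at most $r$ elements of $\mathsf L$. Let $\mathsf L_F\subset\mathsf L$ be spanned by the $\ell$ and $\partial_v$ in (3.1). Choose a basis of a complement of $\mathsf L_F$ among the $t_i$ and $\partial_i$, and let $\mathsf B_F\subset D$ be the span of the ordered monomials in that basis. Then $D=\mathsf B_F\oplus D\mathsf L_F$, compatibly with the filtration. For a stable $V'\subset\bar V$, let $\mathcal M(V')$ be the $D$-submodule generated by all $[V'_F]$.

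**Proposition 3.6.** *For $\kappa$ outside a countable set, and every stable $V'\subset\bar V$, the map*
$$\bigoplus_F\mathsf B_F\otimes V'_F\to\mathcal M(V'),\qquad b\otimes\omega\mapsto b[\omega],$$
*is bijective. The monomials of degree at most $r$ span $\sum_FD_r[V'_F]$.*

*Proof.* Surjectivity and the last claim follow from (3.1) by induction on $r$. It suffices to prove injectivity for $V'=\bar V$.

For a product $q$ of forms $\ell_H$, let $\operatorname{rk}q$ be the dimension of the span of its factors. Let $R_r\subset R$ be the finite dimensional span of the fractions $p/q$, with $p$ a polynomial and $\deg p+\deg q-\operatorname{rk}q\le r$. For each $\kappa$, the space $\mathsf L$ maps $R_r\otimes A/z^n$ into $R_{r+1}\otimes A/z^n$. So our map restricts to maps
$$\bigoplus_F(\mathsf B_F\cap D_r)\otimes\bar V_F\to R_r\otimes A/z^n$$
of free $A/z^n$-modules of finite rank, depending polynomially on $\kappa$. It is enough to show that these are bijective for $\kappa=0$ and $n=1$, which we now assume.

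By partial fractions, $1/q$ is a linear combination of fractions $1/(\ell_1^{m_1}\cdots\ell_k^{m_k})$ of the same degree, with $k=\operatorname{rk}q$ and the $\ell_i$ linearly independent. Each of these is a derivative of order $\deg q-k$ of $1/(\ell_1\cdots\ell_k)$. This gives surjectivity.

Let $R^{(k)}$ be the $D$-submodule spanned by the fractions with $\operatorname{rk}q\le k$. For injectivity it suffices that, for each $k$, the homomorphism
$$\bigoplus_{\operatorname{codim}F=k}(D/D\mathsf L_F)\otimes\mathcal A_F\to R^{(k)}/R^{(k-1)}$$
is injective. The $D/D\mathsf L_F$ are simple and pairwise non-isomorphic, with scalar endomorphisms. So we only need that $[\omega]\notin R^{(k-1)}$ for $0\ne\omega\in\mathcal A_F$.

Restrict to a small $k$-dimensional ball transversal to $F$, centred at a general point of $F$, and remove the hyperplanes. If $\operatorname{rk}q<k$, the factors of $q$ vanishing at the centre are constant in some direction. Integration in that direction shows that $(p/q)\varpi_F$ is exact. But $\omega$ is not exact, by 3.1. $\square$

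From now on we fix $\kappa\neq0$ as in Proposition 3.6, such that no number $\kappa a_F$ is a negative integer. Here $a_F$ is the sum of the $a_{ij}|_{z=0}$ over the hyperplanes containing $F$. Let $\bar V^0$ be the image of $V^0$ in $\bar V$.

**Lemma 3.7.** *The module $\mathcal M(\bar V^0)$ is the minimal extension to $X$ of the restriction of $\mathcal M$ to $\{Q\ne0\}$.*

*Proof.* It has the right restriction, since it contains $1$, and it has no $Q$-torsion. Suppose that it has a non-zero quotient supported on $\{Q=0\}$. The largest such quotient inherits the nilpotent action of $z$. So there is a simple such quotient $\mathcal N$ on which $z$ acts as zero.

Each $\ell_H$ acts on $\mathcal N$ either injectively or locally nilpotently, and the latter happens at least once. Let $Z$ be the intersection of the hyperplanes of the second kind, and let $d=\operatorname{codim}Z$. We show by induction on $m=\operatorname{codim}F$ that $[\omega]$ maps to zero in $\mathcal N$ for all $\omega\in\bar V^0_F$. This will be a contradiction.

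*Case $F\not\supset Z$.* Choose $H\supset F$ with $H\not\supset Z$. By (3.1) and induction, $\ell_H[\omega]$ maps to zero. As $\ell_H$ acts injectively, so does $[\omega]$ map to zero.

*Case $F\supsetneq Z$.* Choose linear coordinates with $Z=\{w_1=\dots=w_d=0\}$, and let $\mathsf E=\sum_{i\le d} w_i\partial_{w_i}$. By Kashiwara's lemma, $\mathsf E$ is diagonalisable on $\mathcal N$ with integer eigenvalues at most $-d$. The $w_i$ with $i\le d$ raise eigenvalues by one, and the other coordinates preserve them.

Set $P=\prod_{H\not\supset Z}\ell_H$, and let $P_0$ be obtained from $P$ by putting $w_1=\dots=w_d=0$. Since $P$ acts injectively on $\mathcal N$ and $P-P_0$ acts locally nilpotently, $P_0$ acts injectively. The function $[\omega]$ is homogeneous of degree $-m$ in $w_1,\dots,w_d$. Hence its image $\bar\omega\in\mathcal N$ satisfies
$$P\,(\mathsf E+m-\kappa a_Z)\,\bar\omega=g\,\bar\omega$$
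for a polynomial $g$ in the ideal $(w_1,\dots,w_d)$. If $\bar\omega\ne0$, take its non-zero component of lowest eigenvalue $j$. We find $\kappa a_Z=j+m\le m-d<0$, contrary to the choice of $\kappa$.

*Case $F=Z$.* We may assume that $\omega=(\eta\wedge\omega_1)_Z$, with $\omega_1\in\bar V^0_G$ and $G\supset Z$ of codimension $d-1$. Apply the second relation in (3.1) to $\omega_1$ and a vector $v\in G\setminus Z$. The left side maps to zero by induction. The terms for flats other than $Z$ map to zero by the first case. So $[\omega]$ maps to zero. $\square$

**3.8. Proof of Theorem 3.3.** Take $n=k+1$. Let $K$ be the kernel of $z$ on $\bar V^0$, and let $K'=K\cap z\bar V^0$. These are stable, and
$$K/K'=V^k/(V^{k+1}+zV^{k-1}).$$
By Proposition 3.6, the module $\mathcal Y=\mathcal M(K)/\mathcal M(K')$ is the subquotient $\ker z/(\ker z\cap\operatorname{im}z)$ of $\mathcal M(\bar V^0)$.

Let $\varphi=\prod_it_i^{\xi_i}$, so that $\eta=\eta|_{z=0}+z\,d\varphi/\varphi$. Let $\mathcal I$ be the minimal extension, from $\{Q\ne0\}$ to $\{\varphi\ne0\}$, of the rank one connection $d+\kappa\eta|_{z=0}$. By Lemma 3.7, after rescaling $z$, the module $\mathcal M(\bar V^0)$ is the module $\mathcal I_n$ of Corollary 2.7. Hence $\mathcal Y$ is semisimple.

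Define a stable $K''$, with $K'\subset K''\subset K$, by
$$K''_F=K_F\quad\text{for }F\neq\{0\},\qquad K''_I=K'_I+\sum_{\dim F=1}\eta\wedge K_F.$$
Let $\mathcal Y''=\mathcal M(K'')/\mathcal M(K')$, and take $\omega\in K_I$. By (3.1), all $t_i$ kill the class of $[\omega]$ in $\mathcal Y/\mathcal Y''$. By semisimplicity, this class lifts to an element $m\in\mathcal Y$ killed by all $t_i$. Taking a homogeneous component, we can assume that $m$ has degree $-N$.

Filter $\mathcal Y$ by the degree of the monomials in Proposition 3.6. As a module over $\mathrm{Sym}(\mathsf L)$,
$$\mathrm{gr}\,\mathcal Y=\bigoplus_F\mathrm{Sym}(\mathsf L/\mathsf L_F)\otimes(K/K')_F.$$
For $F\ne\{0\}$, some $t_i$ acts injectively on the summand for $F$. So the symbol of $m$ lies in the summand for the origin. There, the part of filtration degree $r$ consists of derivatives of order $r$ and has degree $-N-r$. Thus $r=0$, and $m$ is the class of $[\omega']$ for some $\omega'\in K_I$.

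Proposition 3.6 now gives $\omega-\omega'\in K''_I$. Together with (3.1) and $t_im=0$, it also gives $\delta\omega'\in K'$. Finally, Lemma 3.4 shows that $K''_I\subset K'_I+\sum_i\mathbf f_iK_{I\setminus i}$. We absorb the term in $K'_I$ into $\omega'$ and lift to $V^k$. $\square$

## 4. The Jantzen filtration

In this section $\mathfrak g$ is contragredient and $\mathfrak b$ is arbitrary.

**Theorem 4.1.** *For all $\lambda\in\mathfrak h^*$ and all positive $\xi$, the Jantzen layers $Y^k$ are semisimple $\mathfrak g$-modules.*

**4.2.** Fix a sum $\gamma=\sum_{i\in I}\beta_{c(i)}$ of $N\geq 1$ simple roots, and let $|i|$ be the parity of $\beta_{c(i)}$. We apply Section 3 with
$$a_{0i}=(\lambda+z\xi,\beta_{c(i)}),\qquad a_{ij}=-(\beta_{c(i)},\beta_{c(j)}).$$
For $J\subset I$, let $T_J$ be the free $A$-module on the words which use each letter of $J$ once. For $i\notin J$, define $\mathbf y_i:T_J\to T_{J\cup i}$ and $\mathbf x_i:T_{J\cup i}\to T_J$ by
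$$\mathbf y_i(w)=iw,\qquad \mathbf x_i(w\,i\,w')=(-1)^{|i||w|}\Big(a_{0i}+\sum_{j\in w'}a_{ij}\Big)ww',$$
where $|w|$ is the sum of the parities of the letters of $w$. Let $T_J^k$ consist of the elements which are sent into $z^kA\cap A$ by every composition of the $\mathbf x_i$ from $T_J$ to $T_\emptyset=A$.

Define $p:T_J\to\Delta_A$ by $p(i_1\cdots i_m)=y_{c(i_1)}\cdots y_{c(i_m)}v_\lambda$. The commutation relations give, on $T_J$,
$$p\,\mathbf y_i=y_{c(i)}\,p,\qquad x_c\,p=\sum_{i\in J,\ c(i)=c}p\,\mathbf x_i.\tag{4.1}$$

**Lemma 4.3.**

1. *We have $p(T^k_J)\subset\Delta_A^k$, and $p(T^k_I)$ is the weight space of $\Delta^k_A$ for $\lambda+z\xi-\gamma$.*
2. *There are $A$-linear surjections $q:T_J\to V^0_J$ with $q^{-1}(V^k_J)=T^k_J$ for all $k$. They intertwine $\mathbf x_i,\mathbf y_i$ with $\mathbf e_i,\mathbf f_i$, up to signs depending only on $i$ and $J$.*

*Proof.* The inclusion in (1) follows from (4.1). Let $\Sigma$ be the group of permutations of $I$ preserving the function $c$. It acts on $T_I$ by renaming letters, and $p$ is invariant. So each $m\in\Delta^k_A$ of the given weight has a $\Sigma$-invariant preimage $w\in T_I$. For any ordering $i_1,\dots,i_N$ of $I$, equation (4.1) gives
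$$x_{c(i_1)}\cdots x_{c(i_N)}m=|\Sigma|\,(\mathbf x_{i_1}\cdots\mathbf x_{i_N}w)\,v_\lambda.$$
Hence $w\in T^k_I$.

For (2), note that $\mathbf e_i$ acts on the monomial of a tree by deleting the edge at $i$, with a sign, if $i$ is a leaf, and by zero otherwise. It follows that
$$\mathbf e_i\mathbf f_j=-\mathbf f_j\mathbf e_i\quad(i\neq j),\qquad \mathbf e_i\mathbf f_i=a_{0i}+\sum_{j\in J}a_{ij}\quad\text{on }V_J\quad(i\notin J).$$
Set $\epsilon_{ij}=-(-1)^{|i||j|}$. For a word $w=i_1\cdots i_m$, let $\epsilon(w)$ be the product of the $\epsilon_{ij}$ over its inversions, and define $q(w)=\epsilon(w)\,\mathbf f_{i_1}\cdots\mathbf f_{i_m}1$. This map is surjective by Lemma 3.4. If $J$ is the set of letters of $ww'$, then
$$\epsilon(w\,i\,w')=\epsilon(ww')\prod_{j\in w}\epsilon_{ij}\prod_{j\in J,\ j<i}\epsilon_{ij}.$$
This gives the intertwining property, the sign being the last product.

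Finally, the $|J|!$ functionals $\mathbf e_{i_m}\cdots\mathbf e_{i_1}$ on $\mathcal A_J$ are dual to the $|J|!$ forms $\theta_{i_1i_2}\theta_{i_2i_3}\cdots\theta_{i_m0}$. So they form a basis of $\mathcal A_J^*$, and $q^{-1}(V^k_J)=T^k_J$. $\square$

**4.4. Proof of Theorem 4.1.** Take $m\in\Delta_A^k$ of weight $\lambda+z\xi-\gamma$, and write $m=p(w)$ with $w\in T^k_I$. Apply Theorem 3.3 to $q(w)$. Since $\ker q\subset T^{k+1}$, Lemma 4.3(2) gives
$$w=w'+\sum_i\mathbf y_iw_i,\qquad w_i\in T^k_{I\setminus i},\qquad \mathbf x_iw'\in T^{k+1}_{I\setminus i}+zT^{k-1}_{I\setminus i}\quad\text{for all }i.$$
By (4.1), the class of $p(w')$ in $Y=Y^k$ is killed by $\mathfrak n^+$. As $\gamma$ was arbitrary,
$$Y=Y^{\mathfrak n^+}+\mathfrak n^-Y.$$
In particular, $Y$ is generated by singular vectors. The space $Y^{\mathfrak n^+}$ is the orthogonal of $\mathfrak n^-Y$ for the non-degenerate contravariant form. Counting dimensions in each weight space shows that the sum is direct. So the submodule generated by a singular weight vector contains no singular vector of lower weight, and is simple. Thus $Y$ is a sum of simple modules. $\square$

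## 5. The Jantzen middle

We fix a simple reflection $s=s_\alpha$ and a simple $s$-free module $L\in\mathcal O$ on which $h$ has integer eigenvalues. The *Jantzen middle* $U_s(L)$ is the radical of $T_sL$.

**Theorem 5.1.** *For every $\mathfrak g$ in (2.1), we have $T_sL/U_s(L)\cong L$, and $U_s(L)$ is semisimple. More precisely,*
$$U_s(L)\cong\bigoplus_{L'}L'^{\,\oplus\dim\mathrm{Ext}^1_{\mathcal O}(L',L)},$$
*where $L'$ runs over the simple $s$-finite modules in $\mathcal O$.*

Until 5.8 we assume that $\mathfrak g$ is contragredient. Let $G\subset L_f$ be the $\mathfrak g$-submodule of vectors on which $e$ acts nilpotently. Then $G/L$ is the largest submodule of $L_f/L$ which is locally finite for $\mathfrak{sl}(2)$. It is therefore isomorphic to the largest $s$-finite submodule of $T_sL$. For integral weights, the next lemma is contained in [CMa, Theorem 5.12].

**Lemma 5.2.** *We have $U_s(L)\cong G/L$ and $T_sL/U_s(L)\cong L$.*

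*Proof.* Since $\alpha$ is simple for $\mathfrak g_{\bar0}$, each $\alpha$-string of weight spaces of $L$ has bounded multiplicities, and lies in category $\mathcal O$ for $\mathfrak{sl}(2)$. The operator $f$ is injective on $L$, so $e$ is surjective, by the contravariant form. Hence each string is a direct sum of simple Verma modules and projective-injective modules.

For a simple Verma module $M$ of highest weight $-n-1$, with $n\ge0$, the $e$-nilpotent part of $M_f$ consists of the weights at most $n-1$. For a projective-injective module $M$, it is $M$ itself. In both cases, the quotient of $M_f$ by this part has the reflected character of $M$. So the twist of $L_f/G$ has the character of $L$, and is isomorphic to $L$.

Finally, $e$ acts surjectively on $T_sL$, so $T_sL$ has no non-zero $s$-finite quotient. Its radical is thus the twist of $G/L$. $\square$

**5.3.** Assume from now on that $G\ne L$. We construct a module with top $L$, socle $L$ and middle $G/L$, using Mathieu's twisted localisation [Ma]. The formula
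$$\pi_u(a)=\sum_{k\ge0}\binom{-u}{k}(\mathrm{ad}f)^k(a)\,f^{-k}$$
defines an algebra homomorphism $U(\mathfrak g)\to U(\mathfrak g)_f[u]$, since it gives $f^{-u}af^u$ for $u\in\mathbb Z$. Let $\widetilde L$ be $L_f\otimes\mathbb C[u]/(u^2)$, with $\mathfrak g$ acting through $\pi_u$. Both $u\widetilde L$ and $\widetilde L/u\widetilde L$ are isomorphic to $L_f$. The nilpotent part of the action of $h$ is $-2u$, so every submodule is preserved by $u$.

Let $\Theta\subset\widetilde L$ be the submodule of $e$-nilpotent vectors whose image in $\widetilde L/u\widetilde L$ lies in $L$. Then $\Theta\cap u\widetilde L=uG$.

**Lemma 5.4.** *We have $\Theta/uG\cong L$. Every non-zero submodule of $\Theta$ contains $uL$, and every proper submodule is contained in $uG$.*

*Proof.* Take an $\mathfrak{sl}(2)$-highest weight vector in $G/L$, of weight $n-1\geq0$. Dominant Verma modules for $\mathfrak{sl}(2)$ are projective, so it lifts to $m\in G$ with $em=0$ and $hm=(n-1)m$. We have $0\ne f^nm\in L$. Interpolation from integer values of $u$ gives
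$$\pi_u(e)f^jm=(u+j)(n-j-u)f^{j-1}m.$$
So $w=f^nm\otimes1\in\widetilde L$ satisfies
$$e^nw=-n!\,(n-1)!\;um,\qquad e^{n+1}w=0.\tag{5.1}$$
Thus $w\in\Theta\setminus uG$, and $\Theta/uG\cong L$.

A non-zero submodule of $\Theta$ meets $uG$, since it is preserved by $u$. Applying a power of $f$, we see that it meets $uL$, and so contains $uL$.

Now let $\Theta'$ be a submodule not contained in $uG$. Then $\Theta/\Theta'$ is a quotient of $uG/uL$, so it is locally finite for $\mathfrak{sl}(2)$. On such a module, $e^{n+1}$ is injective in weight $-n-1$. By (5.1), we get $w\in\Theta'$ and then $um\in\Theta'$. The classes of the vectors $m$ generate $G/L$, so $\Theta'=\Theta$. $\square$

**5.5.** Neither $\Theta$ nor Theorem 5.1 depends on the odd part of $\mathfrak b$. We may therefore assume that some $\beta\in\{\alpha,\alpha/2\}$ is a simple root of $\mathfrak b$. To find such a $\mathfrak b$, take a real functional on the root lattice which vanishes only on the roots proportional to $\alpha$ and is positive on the other simple roots of $\mathfrak g_{\bar 0}$, and perturb it to be positive on $\alpha$.

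Let $x,y$ be the generators for $\beta$, and let $\mathfrak l$ be the Levi subalgebra generated by $\mathfrak h,x,y$. In a Verma module for $\mathfrak l$ we have $xy^kv_\lambda=c_k(\lambda)y^{k-1}v_\lambda$, where
$$c_k(\lambda)=k\big((\lambda,\beta)-\tfrac{k-1}2(\beta,\beta)\big)\quad\text{if $\beta$ is even},$$
$$c_{2j}(\lambda)=-j(\beta,\beta),\qquad c_{2j+1}(\lambda)=(\lambda,\beta)-j(\beta,\beta)\quad\text{if $\beta$ is odd}.$$
Since $(\beta,\beta)\neq0$, we have $c_k(\lambda)=0$ for at most one $k\geq1$. For that $k$ and positive $\xi$, the element $c_k(\lambda+z\xi)$ is a non-zero multiple of $z$.

Write $L=L(\mu)$. Let $\mathcal C$ be the category of $\mathfrak g$-modules which are sums of finite dimensional *generalised* weight spaces, with weights in $\mu+\mathbb Z\beta-\sum_c\mathbb Z_{\geq0}\beta_c$. It contains $\Theta$. For $M\in\mathcal C$, let $M^\flat$ be the sum of the generalised weight spaces for $\mu+\mathbb Z\beta$. This defines an exact functor to $\mathfrak l$-modules. By the PBW theorem, $(U(\mathfrak g)M')^\flat=M'$ for every $\mathfrak l$-submodule $M'\subset M^\flat$. The module $S=L^\flat$ is simple, and it is the Verma module for $\mathfrak l$ of highest weight $\mu$, as $f$ acts injectively.

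We call $M\in\mathcal C$ *short* if it has a filtration with three semisimple layers, possibly zero. Let $\mathcal K$ be the class of $\mathfrak l$-modules which are subquotients of $M^\flat$ for some short $M$. It is closed under finite direct sums and subquotients. Hence, for $M_1,M_2\in\mathcal K$, the classes in $\mathrm{Ext}^1_{\mathfrak l}(M_1,M_2)$ whose middle term lies in $\mathcal K$ form a linear subspace.

**Lemma 5.6.** *We have $\Theta^\flat\in\mathcal K$.*

*Proof.* For $\lambda\in\mu+\mathbb Z\beta$ and positive $\xi$, consider the decreasing chain of lattices
$$P^k(\lambda)=\sum_{a\in\mathbb Z}z^a\Delta_A^{k-2a}(\lambda)\ \subset\ \Delta_A(\lambda)[z^{-1}].$$
The image of $z^a\Delta_A^{k-2a}$ in $P^k/P^{k+1}$ is a quotient of $Y^{k-2a}$. By Theorem 4.1, $P^k/P^{k+1}$ is semisimple. So every $P^k/P^{k+3}$ is short. We compute the $\flat$-parts from
$$\langle y^iv_\lambda,y^iv_\lambda\rangle=\prod_{k=1}^ic_k(\lambda+z\xi).$$

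First take $\lambda=\mu$. Since $S$ is simple, all these products are units. Hence $P^k(\mu)^\flat=z^{\lceil k/2\rceil}\Delta_A(\mu)^\flat$, and $\mathcal K$ contains
$$(P^0(\mu)/P^3(\mu))^\flat=\Delta_A(\mu)^\flat/z^2\Delta_A(\mu)^\flat.$$
Any self-extension of $S$ is induced from its generalised $\mu$-weight space. So $\mathrm{Ext}^1_{\mathfrak l}(S,S)\cong\mathfrak h^*$, and the displayed module corresponds to $\xi$. As the positive $\xi$ span $\mathfrak h^*$, all self-extensions of $S$ lie in $\mathcal K$.

By Lemma 5.4, $\Theta^\flat$ is an extension of $S$ by $G^\flat$. The module $S_f$ has basis $y^iv_\mu$ with $i\in\mathbb Z$. Its subquotient $G^\flat/S$ is locally finite for $\mathfrak{sl}(2)$, hence finite dimensional. Therefore $G^\flat$ is the Verma module for $\mathfrak l$ of highest weight $\lambda=\mu+n\beta$, for some $n\ge0$. If $n=0$ we are done.

Let $n>0$, so that $c_n(\lambda)=0$. The above product is then a unit for $i<n$, and $z$ times a unit for $i\geq n$. Hence
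$$\Xi=(P^{-1}(\lambda)/P^2(\lambda))^\flat\in\mathcal K$$
has as a basis the vectors $y^iv_\lambda$ for $i\ge0$ and $z^{-1}y^iv_\lambda$ for $i\geq n$. It is an extension of $S$ by $G^\flat$. In particular, $G^\flat\in\mathcal K$.

Set $E=G^\flat/S$ and consider the exact sequence
$$\mathrm{Ext}^1_{\mathfrak l}(S,S)\to\mathrm{Ext}^1_{\mathfrak l}(S,G^\flat)\to\mathrm{Ext}^1_{\mathfrak l}(S,E).$$
An extension of $S$ by $E$ has a one-dimensional $\mu$-weight space, and it splits exactly when $x$ kills that space. As $\dim E_{\mu+\beta}=1$, the last term has dimension at most one. It is spanned by the image of $\Xi$, because $x(z^{-1}y^nv_\lambda)$ is a non-zero multiple of $y^{n-1}v_\lambda$.

So the middle term is spanned by $\Xi$ and the push-outs of self-extensions $S'$ of $S$. Such a push-out is a quotient of $S'\oplus G^\flat$, so it lies in $\mathcal K$. Thus every extension of $S$ by $G^\flat$ lies in $\mathcal K$. $\square$

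**Lemma 5.7.** *The module $\Theta$ is short.*

*Proof.* By Lemma 5.6, there are a short module $M$, an $\mathfrak l$-submodule $M'\subset M^\flat$ and a surjection $M'\to\Theta^\flat$. Let $\Gamma\subset M\oplus\Theta$ be the $\mathfrak g$-submodule generated by the graph of this surjection. Then $\Gamma^\flat$ is that graph, so $(\Gamma\cap\Theta)^\flat=0$. By Lemma 5.4, this forces $\Gamma\cap\Theta=0$, so $\Gamma$ embeds in $M$. By the same lemma, $\Theta^\flat$ generates $\Theta$, so $\Gamma$ surjects onto $\Theta$. Hence $\Theta$ is a subquotient of $M$. $\square$

**5.8. Proof of Theorem 5.1.** First let $\mathfrak g$ be contragredient. We may assume that $G\neq L$. Take a filtration $0\subset\Theta_1\subset\Theta_2\subset\Theta$ with semisimple layers. Lemma 5.4 gives $\Theta_1\subset uL$ and $uG\subset\Theta_2$. So $U_s(L)\cong uG/uL$ is a subquotient of $\Theta_2/\Theta_1$, and is semisimple.

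Next, a simple highest weight module for $\mathfrak{gl}(n|n)$ remains simple over $\mathfrak{sl}(n|n)$. Indeed, every non-zero submodule contains the line of $\mathfrak n^+$-invariants, which generates the module under $\mathfrak n^-$. Every simple module in $\mathcal O$ for $\mathfrak{sl}(n|n)$ arises in this way, because it is a quotient of a module induced from a simple highest weight module of the even part, and that induced module extends to $\mathfrak{gl}(n|n)$. Restriction commutes with $T_s$. Hence $T_sL$ is again an extension of $L$ by a semisimple $s$-finite module. This submodule is the radical, since $T_sL$ has no $s$-finite quotient. The case of $\mathfrak{psl}(n|n)$ follows by inflation to $\mathfrak{sl}(n|n)$.

It remains to find the multiplicities. For a simple $s$-finite module $L'$ we have $L'_f=0$. As localisation is flat, $\mathrm{Hom}_{\mathfrak g}(L',L_f)$ and $\mathrm{Ext}^1_{\mathfrak g}(L',L_f)$ vanish. Therefore
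$$\mathrm{Ext}^1_{\mathfrak g}(L',L)\cong\mathrm{Hom}_{\mathfrak g}(L',L_f/L)\cong\mathrm{Hom}_{\mathfrak g}(L',U_s(L)).$$
Each non-split extension embeds in the weight module $L_f$, so it belongs to $\mathcal O$. $\square$

## 6. The primitive spectrum

**Theorem 6.1.** *Let $\mathfrak g$ be any Lie superalgebra in (2.1), with any Borel subalgebra. For all $\lambda,\nu\in\mathfrak h^*$,*
$$J(\nu)\subset J(\lambda)\quad\Longleftrightarrow\quad\nu\unlhd\lambda.$$
*In particular, for integral weights the inclusion order is the KL order of* [CMu].

*Proof.* By Theorem 2.4, it suffices to show that $\unlhd^c$ and $\unlhd$ have the same non-trivial generating relations. Fix $\nu$ and a simple reflection $s$.

If $L(\nu)$ is $s$-finite, then $T_sL(\nu)=0$, and $s$ gives no relation starting at $\nu$ in either order.

If $\nu(h)\notin\mathbb Z$, then $T_sL(\nu)=L(s*\nu)$, which gives relation 2.3(2). Relation 2.3(1) does not occur for $s$, since $h$ has integer eigenvalues on $s$-finite modules.

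In the remaining case Theorem 5.1 applies. The composition factors of $T_sL(\nu)$ other than $L(\nu)$ are exactly the $s$-finite modules $L(\lambda)$ with $\mathrm{Ext}^1_{\mathcal O}(L(\lambda),L(\nu))\ne0$. This is relation 2.3(1). $\square$

**Remark 6.2.** The theorem does not extend to all classical Lie superalgebras. For $\mathfrak{pe}(2)$, Chen [Ch, Section 3.2] exhibits a Jantzen middle $U_s(L)$ with two non-isomorphic composition factors and simple socle. Let $L'$ be the factor outside the socle. Then $\operatorname{Ann}L\subset\operatorname{Ann}L'$ by [CMa, Lemma 5.15], whereas $\mathrm{Ext}^1_{\mathcal O}(L',L)=0$ by the last step of 5.8. As there is only one simple reflection, no chain of relations 2.3(1) leads from $L$ to $L'$.
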